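\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbB}{{\mathbb B}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Un}{\operatorname{U}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\w}{\wedge}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Almost Bochner-K\"ahler metrics}
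\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kamishima and Bryant, a compact K\"ahler manifold of complex
dimension $n\ge2$ whose Bochner curvature $B$ vanishes is locally symmetric.
This article proves the corresponding pinching theorem, with a constant that
depends only on~$n$. If $|B|\le\eps(n)|R|$ at every point, where $R$ is the
full curvature, then the manifold is either flat or a holomorphic
$\CP^p$-bundle, $0\le p\le n$, over a K\"ahler manifold that is almost
complex hyperbolic. Moreover, the metric is uniformly close to an almost
locally symmetric one. Nothing is assumed about Ricci curvature, diameter,
volume, or injectivity radius.

If $\eps$ is also allowed to depend on the Euler characteristic, the manifold
is diffeomorphic to a Bochner-K\"ahler manifold. When $n\ge3$, this dependence
cannot be removed.
\end{abstract}

\maketitle
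\tableofcontents

\section{Introduction}\label{sec:intro}

When the vanishing of some part of the curvature forces a compact manifold to
be standard, one asks whether it is enough for that part to be small compared
with the whole. For the Bochner curvature~$B$, the totally trace-free part of
the curvature~$R$ of a K\"ahler metric, this question is as old as the tensor.
The vanishing theorems in Bochner's paper~\cite{Bo} already allow $B$ to be
small relative to the least eigenvalue of the Ricci tensor.

The case $B=0$, that of \emph{Bochner-K\"ahler} metrics, is well understood.
Let $M^p_c$ be the simply-connected complex space form of dimension~$p$ and
holomorphic sectional curvature~$c$. Bryant~\cite[Corollary~5]{Br} proved that
every compact Bochner-K\"ahler manifold of dimension $n\ge2$ is a quotient of
some $M^p_c\times M^{n-p}_{-c}$. The statement goes back to
Kamishima~\cite{Ka}. It has since been taken up for special symplectic
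connections~\cite{CS}, for klt varieties~\cite{Iw}, and for metrics with
coclosed Bochner tensor~\cite{Wa}. These extensions all assume an exact
equation. The known results about small~$B$, on the other hand, start from
strong control of the Ricci tensor. Bochner takes it to be positive, the
isolation theorems of~\cite{IK,CDLR} concern Einstein or constant scalar
curvature metrics, and Deraux and Seshadri~\cite{DS} estimate the Chern
numbers of almost quarter-pinched negatively curved metrics.

Say that a K\"ahler metric is \emph{$\eps$-pinched} if
\[
|B|\le\eps\,|R|\qquad\text{at every point.}
\]
Theorem~\ref{thm:main}, the main result, describes the compact
$\eps$-pinched manifolds when $\eps$ is smaller than a constant depending only
on~$n$. Such a manifold is either flat or a holomorphic $\CP^p$-bundle over a
K\"ahler manifold whose holomorphic sectional curvature is negative and
pointwise almost constant. In the second case, the metric is uniformly close
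to a cohomologous K\"ahler metric whose curvature is everywhere close to that
of $M^p_c\times M^{n-p}_{-c}$. No derivative of~$B$ is assumed to be small,
and the metric may be arbitrarily collapsed. The case $B=0$ gives back the
theorem of Kamishima and Bryant.

One would like to conclude that the manifold is diffeomorphic to a
Bochner-K\"ahler manifold. Theorem~\ref{thm:diffeo} proves this when $\eps$
may also depend on the Euler characteristic. Theorem~\ref{thm:example} shows
that, for every $n\ge3$, it is false with an $\eps$ depending only on~$n$.

The difficulty is that the Kamishima-Bryant theorem holds neither locally nor
for orbifolds. Bryant found non-symmetric Bochner-K\"ahler metrics on weighted
projective spaces, as well as complete ones with cusps on~$\bbC^n$
\cite[Theorems~10 and~11]{Br}. A compactness argument alone cannot exclude
these as local limits of collapsing manifolds. Worse, the conserved quantities
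of a Bochner-K\"ahler metric are now only approximately conserved, and could
drift over long distances.

The non-symmetric limits are excluded here by two global arguments. In the
first, one tries to copy a holomorphic sphere from the limit into the
manifold. The attempt yields a disc bounded by a short geodesic loop, and the
holonomy around this loop provides conserved quantities whose drift is
controlled by the length of the loop. Maximizing the area of the disc then
shows that the loop is trivial (Proposition~\ref{prop:sphere}). The limits
that this argument does not reach are excluded by an Euler class
(Proposition~\ref{prop:cusp}).

The structure equations are Bryant's. Their matrix form
in~\S\ref{ssec:matrix} expresses Webster's link with spherical CR
geometry~\cite{We}, as developed in~\cite{Ka,DG,CS}. The use of the holonomy
of short loops comes from Gromov~\cite{Gr1}, and the variational argument is
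in the spirit of Weinstein's work on perturbed periodic orbits~\cite{Wn}. The
smoothing in the Appendix uses non-injective charts, as in~\cite{PWY}.

\section{The Structure Equations}\label{sec:structure}

Throughout, $n\ge2$, manifolds are connected, and metrics are smooth.

\subsection{The structure function}
On the unitary coframe bundle of a K\"ahler manifold, let $\omega$ be the
$\bbC^n$-valued tautological form and $\phi$ the connection form. The K\"ahler
form is $\Omega=-\frac i2\,\omega^*\w\omega$. For any K\"ahler metric, define
a Hermitian matrix~$H$, its trace~$h$, and a vector~$T$ by
\[
\beta:=\tfrac1{n+2}\tr d\phi=\omega^*\w(H+h)\,\omega,\qquad
dh=T^*\omega+\omega^*T .
\]
Define a real function $V$ by requiring that the real endomorphism
$\nabla T-(H^2+hH+V)$ of the tangent space have trace zero. Put
$S=H+\frac12h$. Bryant~\cite[\S2.3]{Br} showed that, when $B=0$,
\begin{equation}\label{eq:curv}
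d\phi+\phi\w\phi=S\,\omega^*\w\omega-S\omega\w\omega^*-\omega\w\omega^*S
+(\omega^*\w S\omega)\,I
\end{equation}
and
\begin{equation}\label{eq:str}
\begin{aligned}
\nabla H&=T\omega^*+\omega T^*,\qquad \nabla T=(H^2+hH+V)\,\omega,\\
dV&=h\,(T^*\omega+\omega^*T)+T^*H\omega+\omega^*HT .
\end{aligned}
\end{equation}

A value $\sigma=(H,T,V)$ of the structure function will be called a
\emph{state}. Dividing the metric by~$c$ replaces $\sigma$ by
$c\cdot\sigma=(cH,c^{3/2}T,c^2V)$, and so multiplies
\[
\kappa=\bigl(|H|^{12}+|T|^8+V^6\bigr)^{1/12}
\]
by~$c$. Substituting a piecewise continuous \emph{control} $w(t)\in\bbC^n$
for~$\omega$ turns \eqref{eq:str} into an ordinary differential equation. It
governs the state in a parallel coframe along a curve with velocity~$w$. The
\emph{orbit} of a state consists of the states that can be reached from it by
solutions of such equations and by the action of~$\Un(n)$. The orbits
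partition the space of states, and $\{0\}$ is an orbit.

\subsection{Matrix form}\label{ssec:matrix}
Give the bundle $\cT=\bbC e_0\oplus TM\oplus\bbC e_\infty$ the Hermitian form
$\la z,z\ra=|z'|^2-2\Re(\bar z_0z_\infty)$, of signature $(n{+}1,1)$ and
conjugate-linear in its first argument. Norms $|\cdot|$ will refer to the
obvious positive definite form. Set
\begin{equation}\label{eq:A}
A=\begin{pmatrix}-\frac h2&-T^*&\frac{h^2}4-V\\0&H&T\\1&0&-\frac h2\end{pmatrix},
\qquad
\Gamma=\begin{pmatrix}0&\omega^*S&\frac12(\omega^*T-T^*\omega)\\
\omega&\phi&S\omega\\0&\omega^*&0\end{pmatrix}.
\end{equation}
Then $A$ is self-adjoint and trace-free, and $\nabla=d+\Gamma$ is a connection
that preserves $\la\,,\ra$. Note that
\[
\nabla e_0=\omega,\qquad \la e_0,Ae_0\ra=-1,\qquad \la Ae_0,Ae_0\ra=h .
\]
Let $F$ be the curvature of~$\nabla$. Multiplying out, one finds that
\eqref{eq:curv} and \eqref{eq:str} give
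\begin{equation}\label{eq:tractor}
\nabla A=0,\qquad F=2i\,\Omega\,A+\beta\,I .
\end{equation}
In particular, the conjugacy class of $A$ is constant on each orbit. When
$T=0$, the characteristic polynomial of~$A$ is $\det(t-H)\,(t^2+ht+V)$.
Replacing $\sigma$ by $c\cdot\sigma$ replaces $A$ by the conjugate of $cA$
under $\operatorname{diag}(c^{1/2},I,c^{-1/2})$.

\subsection{Bounded orbits}
Call a state a \emph{vertex} if $T=0$, if $t^2+ht+V=(t-a)(t-b)$ with $a>b$,
and if the eigenvalues of $H$ lie in~$[b,a]$. At a vertex, $A$ is
diagonalizable. The vector $e_0$ is then the sum of an $a$-eigenvector and a
$b$-eigenvector whose squares are $-1/(a-b)$ and $1/(a-b)$.

A vertex is \emph{symmetric} if $H$ has no eigenvalue in~$(b,a)$. In that case
\eqref{eq:curv} is the curvature of $M^p_c\times M^{n-p}_{-c}$, where
$c=4(a-b)$ and $p$ is the multiplicity of~$b$ in~$H$.

\begin{lemma}\label{lem:orbit}
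Let $\cO\ne\{0\}$ be a bounded orbit.
\begin{enumerate}
\item The function $h$ attains its maximum over $\overline\cO$ at a vertex.
Hence the eigenvalues of~$A$ are real, the largest being~$a$ and the
smallest~$b<a$.
\item For each state in~$\cO$, the generalized $a$-eigenspace~$\cF$ of~$A$ has
positive definite orthogonal complement, and
\[
(A-a)z=-\la\nu,z\ra\,\nu\qquad(z\in\cF)
\]
for some $\nu\in\cF$ with $\la\nu,\nu\ra=0$, possibly $\nu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact set $\overline\cO$ is a union of orbits. For a constant control,
$\dot h=2\Re T^*w$ and $\ddot h=2w^*(H^2+hH+V)w$. At a maximum of~$h$,
therefore, $T=0$ and $H^2+hH+V\le0$. This is a vertex unless all the
eigenvalues of~$A$ coincide, that is, unless $A$ is nilpotent. But if $A$ is
nilpotent, every state in~$\overline\cO$ with $T=0$ is zero. Then both extreme
values of~$h$ vanish, so $T\equiv0$ and $\cO=\{0\}$. This proves~(1).

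Next, $\la z,Az\ra\le0$ for every null vector~$z$. To see this, fix~$A$, and
let $\mathcal Q$ be the set of null vectors $v$ with $\la v,Av\ra=-1$. Given
$v\in\mathcal Q$, take $e_0=v$, $e_\infty=Av+\frac12\la Av,Av\ra v$, and an
orthonormal basis of $\{v,Av\}^\perp$. In this basis $A$ has the
form~\eqref{eq:A}. Thus $v$ determines a state up to~$\Un(n)$, with
$h=\la Av,Av\ra$. Moving $v$ along $iv$ or $iAv$ does not change this state,
while a control moves $v$ in an arbitrary direction in~$\{v,Av\}^\perp$. These
directions span $T_v\mathcal Q$, so an entire component of~$\mathcal Q$ gives
states in~$\cO$.

Consequently, in the sphere $S^{2n+1}$ of null lines, the set
$\{\la v,Av\ra<0\}$ has a component on which
$|\la Av,Av\ra|\le C|\la v,Av\ra|$. At a boundary point of this component, $v$
and $Av$ span a totally null subspace, so $v$ is an eigenvector. Since $A$ is
not scalar, the null eigenlines lie in finitely many points and subspheres of
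codimension at least two. They do not disconnect~$S^{2n+1}$, so the component
is dense, which proves the inequality.

The signatures of the generalized eigenspaces are constant on~$\overline\cO$.
Inspecting a vertex shows that $\cF^\perp$ is positive definite. Suppose that
the nilpotent operator $\mathcal N=(A-a)|_\cF$ is not zero. Choose $\nu\ne0$
in both its kernel and its image. Then $\nu$ is null, and $\mathcal N$ induces
zero on the definite space $\nu^\perp/\bbC\nu$. Choose a null $\nu'\in\cF$
with $\la\nu,\nu'\ra=-1$. For $z'\in\cF$ orthogonal to $\nu$ and~$\nu'$, the
vector $z=\nu'+z'+\frac12\la z',z'\ra\nu$ is null, so
\[
0\ge\la z,\mathcal Nz\ra=\la\nu',\mathcal N\nu'\ra+2\Re\la\nu',\mathcal Nz'\ra .
\]
As $z'$ is arbitrary and $\mathcal Nz'\in\bbC\nu$, this forces
$\mathcal Nz'=0$. Thus $\mathcal N$ is a negative multiple of
$\la\nu,\cdot\,\ra\nu$, and rescaling $\nu$ gives~(2).
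\end{proof}

\subsection{Geodesic discs}\label{ssec:discs}
Consider a state with $T=0$ and a unit eigenvector $w$ of~$H$ with
eigenvalue~$\lambda_0$. Put $Q(t)=(t-\lambda_0)(t^2+ht+V)$. Under the constant
control~$w$, the matrix $H$ changes only in its eigenvalue $\lambda$ on~$w$,
and $T=\tau w$. The cubic $(t-\lambda)(t^2+ht+V)+\tau^2$ remains equal
to~$Q(t)$. Hence
\begin{equation}\label{eq:ode}
\dot\lambda=2\tau,\qquad\dot\tau=Q'(\lambda),\qquad\tau^2=Q(\lambda).
\end{equation}
By~\eqref{eq:curv}, $iw$ is an eigenvector of the Jacobi operator, with
eigenvalue $-8\lambda-4h=-2Q''(\lambda)$. The same holds for each control
$e^{i\theta}w$.

If $Q'(\lambda_0)\ne0$, the Jacobi field with initial value~$0$ and initial
derivative~$iw$ is therefore $\bigl(\tau/Q'(\lambda_0)\bigr)\,iw$. So the disc
$\Delta(t,\theta)=\exp(te^{i\theta}w)$, $0\le t\le L$, satisfies
\begin{equation}\label{eq:disc}
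\int_\Delta\Omega=\pi\,\frac{\lambda(L)-\lambda_0}{Q'(\lambda_0)},\qquad
\operatorname{length}(\partial\Delta)=2\pi\left|\frac{\tau(L)}{Q'(\lambda_0)}\right|.
\end{equation}
These quantities are computed from the control equation and the Jacobi
equation alone, so they depend smoothly on the data. No global
Bochner-K\"ahler manifold realizing the state is needed.

\section{Sequences and Limits}\label{sec:limits}

\subsection{Regularization}
Write $o(1)$ for a quantity that tends to zero uniformly as $j\to\infty$. A
sequence $(M_j,g_j)$ of compact K\"ahler $n$-manifolds will be called
\emph{asymptotically Bochner-K\"ahler} if $\kappa>0$ everywhere and, for each
$k\ge0$,
\[
|\nabla^kR|\le C_k\,\kappa^{1+k/2},\qquad
|\nabla^kB|\le o(1)\,\kappa^{1+k/2},
\]
with $C_k$ independent of~$j$.

\begin{proposition}\label{prop:smooth}
Let $(M_j,g_j)$ be compact, not flat, and $\eps_j$-pinched, with $\eps_j\to0$.
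Then, for large~$j$, there are K\"ahler metrics $g_j'$ in the class of~$g_j$,
with $|g'_j-g_j|_{g_j}=o(1)$, that form an asymptotically Bochner-K\"ahler
sequence.
\end{proposition}

The proof is in the Appendix. From now until \S\ref{ssec:main}, fix an
asymptotically Bochner-K\"ahler sequence. Subsequences will be taken freely,
and the index~$j$ will often be dropped.

\subsection{The limit set}
The function $\kappa^{-1/2}$ is uniformly Lipschitz. Rescale so that $\kappa=1$
at a given point, and pull back by the exponential map to a small fixed ball.
The resulting K\"ahler structures subconverge smoothly to Bochner-K\"ahler
structures. It follows that, after rescaling at any point, the equations
\eqref{eq:curv}, \eqref{eq:str}, \eqref{eq:tractor} and their derivatives hold
there up to~$o(1)$.

One may assume that the compact sets of normalized states
$\kappa^{-1}\cdot\sigma$ of~$M_j$ converge in the Hausdorff sense. Let
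$\Lambda$ be the set of all rescalings of states in the limit. It is closed in
the space of nonzero states. It is also a union of orbits. Indeed, any control
can be realized by a curve in the compact manifold~$M_j$, and by Gronwall's
inequality the state along this curve converges to the solution of the exact
equation.

\begin{lemma}\label{lem:bounded}
Every orbit in $\Lambda$ is bounded, and its closure lies in~$\Lambda$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the spectral radius of~$A$. It is constant on orbits and
scales like~$\kappa$. So it suffices to find $c>0$ with $\varrho\ge c\kappa$
on~$\Lambda$.

If there is none, then for each $c>0$ the set
$\{\varrho\le c\kappa\}\subset M_j$ is nonempty for large~$j$. Choose a point
of this set at which $\kappa$ is largest, rescale so that $\kappa=1$ there,
and let $\sigma_c$ be a limit of the states at these points. Then
$\varrho(\sigma_c)\le c$. Moreover $\kappa\le1$ on the orbit of~$\sigma_c$,
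since a state in that orbit with $\kappa>1$ would be approximated at points
that contradict the choice just made. Letting $c\to0$ gives a state with
$\kappa=1$, $\varrho=0$, and bounded orbit. This contradicts
Lemma~\ref{lem:orbit}.
\end{proof}

Thus, after rescaling at a point, $\kappa$ lies between positive constants on
any ball of fixed radius once $j$ is large. All the approximate equations hold
on such a ball. By Lemma~\ref{lem:orbit}, $\Lambda$ contains a vertex.

\subsection{Holonomy}
Let $\gamma:[0,1]\to M$ be a loop that bounds a given disc~$\Delta$, and let
$\Pi_s$ be parallel transport in~$\cT$ along $\gamma|_{[0,s]}$. Put
\[
x=\int_\Delta\Omega,\qquad K=e^{-\int_\Delta\beta}\,\Pi_1^{-1}.
\]
Vary the loop, together with its base point and the disc, with variation
field~$Y$ along~$\gamma$. Stokes' theorem and the variation formula for
parallel transport give
\[
\dot x=\int_0^1\Omega(Y,\dot\gamma)\,ds,\qquad
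(\nabla K)K^{-1}=\int_0^1\Pi_s^{-1}(F-\beta)(Y,\dot\gamma)\,\Pi_s\,ds .
\]
For loops of bounded length, in a region where $\kappa$ is comparable to~$1$,
the approximate form of~\eqref{eq:tractor} therefore gives
\begin{equation}\label{eq:var}
(\nabla K)K^{-1}=2i\,\dot x\,A+o(1)\int_0^1|Y|\,|\dot\gamma|\,ds .
\end{equation}
If $\Delta$ is swept out, with bounded total area, by loops of bounded length
at the base point, then integrating~\eqref{eq:var} yields
\begin{equation}\label{eq:hol}
K=e^{2ixA}+o(1).
\end{equation}

\section{Global Geometry}\label{sec:global}

There are two cases, according to whether or not $\Lambda$ contains a vertex
with $H\ne aI$. In the proofs of the next three propositions, $\delta>0$ is a
small fixed number. The constants $C$ and those implied by $O(\cdot)$ are
independent of $j$ and~$\delta$, and $j$ is large in terms of~$\delta$.

\subsection{Closing up a sphere}

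\begin{proposition}\label{prop:sphere}
Suppose that $\Lambda$ contains a vertex $\sigma^\circ$ with $H\ne aI$,
normalized so that $a-b=1$. Then $\sigma^\circ$ is symmetric. After passing to
a subsequence and rescaling each $g_j$ by a constant, the states of~$M_j$
converge uniformly to $\Un(n)\cdot\sigma^\circ$.
\end{proposition}

\begin{proof}
Rescale so that $\sigma^\circ$ is a limit of states of~$M_j$. Write $H^\circ$
and $A^\circ$ for its matrices, and let $\mu<a$ be the least eigenvalue
of~$H^\circ$. Let $U\subset M_j$ be the compact set of points at which
$|\sigma-\sigma^\circ|\le\delta$ in some coframe. Such coframes will always be
used.

Near~$U$, the spectrum of~$A$ falls into clusters around the distinct
eigenvalues of~$A^\circ$. The corresponding spectral projections have
covariant derivative~$o(1)$. Write
\[
\cT=\cF\oplus\cM\oplus\cE,
\]
where $\cF$ belongs to the cluster at~$a$, $\cE$ to the cluster at~$b$, and
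$\cM$ to the remaining clusters. At $\sigma^\circ$ one has
$\cM\subset\bbC^n$ and
$\cE\oplus\cF=\bbC e_0\oplus E\oplus\bbC e_\infty$, where $E\subset\bbC^n$ is
the sum of the $a$- and $b$-eigenspaces of~$H^\circ$.

\emph{A disc with short boundary.}
First consider the exact equations at~$\sigma^\circ$, with $w$ a unit
$\mu$-eigenvector of~$H^\circ$. The cubic of~\S\ref{ssec:discs} is
$Q=(t-a)(t-\mu)(t-b)$. If $\mu>b$, then by~\eqref{eq:ode} the eigenvalue
$\lambda$ falls from $\mu$ to~$b$ in a finite time~$L$, at which point $T=0$
again. By~\eqref{eq:disc}, the disc of radius~$L$ centered at this endpoint and
tangent to the geodesic has area $\pi(\mu-b)/Q'(b)=\pi$ and boundary of length
zero. If $\mu=b$, the state is constant and the relevant curvature is~$4$, so
the same is true with $L=\pi/2$.

Now let $y\in U$. Let $w\in T_yM$ be a unit vector in the sum of the
eigenspaces of~$H$ with eigenvalues near~$\mu$. Let $y'$ and $w'$ be the
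position and velocity of the geodesic $\exp_y(tw)$ at time~$L$. By smooth
dependence, the disc
\[
(t,\theta)\mapsto\exp_{y'}(-te^{i\theta}w'),\qquad0\le t\le L,
\]
has symplectic area $\pi+O(\delta)$, and its boundary is a loop at~$y$ of
length~$O(\delta)$.

Since the curvature is bounded, $\exp_y$ is a local diffeomorphism on a ball of
fixed radius. So the boundary loop lifts to a path from~$0$ to some
$\xi\in T_yM$ with $|\xi|=O(\delta)$. Adding the cone over this path produces
a disc bounded by the geodesic loop $\gamma(s)=\exp_y(s\xi)$. Let $x$ and $K$
be its area and holonomy.

The vector $\xi$ varies continuously in a discrete set as $w$ varies over a
connected sphere. Hence $\xi$, $x$, and $K$ do not depend on~$w$. They are
smooth functions of~$y$ near~$U$, they satisfy~\eqref{eq:hol}, and
$x=\pi+O(\delta)$. If the states at a sequence of points tend
to~$\sigma^\circ$, then $x\to\pi$ at those points. Also $|dx|\le C|\xi|$.

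\emph{Conserved quantities.}
Let $\nabla'$ be the block diagonal part of~$\nabla$ with respect to the
clusters. It differs from~$\nabla$ by~$o(1)$, and it too
satisfies~\eqref{eq:tractor} up to~$o(1)$. Let $K'$ be defined like~$K$, but
using the $\nabla'$-holonomy of~$\gamma$. Then $K'=e^{2ixA}+o(1)$, and $K'$ is
within $O(\delta)$ of a scalar on each block. Taking the appropriate branch of
the logarithm on each block, write
\[
K'=e^{2i\cL},\qquad\cL=xA+o(1).
\]
By~\eqref{eq:var}, $(\nabla'K')K'^{-1}=2iA\,dx+o(1)|\xi|$. Hence
\[
d\tr\cL^l=l\,\tr(\cL^{l-1}A)\,dx+o(1)|\xi|
=l\,(\tr\cL^l)\,\frac{dx}x+o(1)|\xi| .
\]
So the vector $\mathbf I=(x^{-l}\tr\cL^l)_{1\le l\le n+2}$ satisfies
\begin{equation}\label{eq:cons}
\mathbf I=(\tr A^l)_{1\le l\le n+2}+o(1),\qquad |d\mathbf I|\le o(1)\,|\xi| .
\end{equation}
The factor $|\xi|$ in the last estimate is the essential gain.

\emph{The gradient of the area.}
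Let $\pi_\cM$ be the spectral projection onto~$\cM$, and let $Z\subset U$ be
the zero set of $\pi_\cM e_0$. Since
$\nabla(\pi_\cM e_0)=\pi_\cM\omega+o(1)$, this section has uniformly
surjective derivative. So $Z$ is a submanifold whose tangent spaces are within
$O(\delta)$ of~$E$, and $Z$ contains points~$y^\circ_j$ whose states tend
to~$\sigma^\circ$. I claim that
\begin{equation}\label{eq:grad}
\bigl|d(x|_Z)\bigr|\ge\tfrac12|\xi| .
\end{equation}

Let $y\in Z$. The section $\pi_\cM e_0$ vanishes at both ends of~$\gamma$, and
its second derivative along~$\gamma$ is $O(|\xi|^2)$. So its first derivative
is $O(|\xi|^2)$ as well, and $\xi$ lies within $C\delta|\xi|$ of~$E$.

By~\eqref{eq:hol}, $\Pi_1^{-1}$ is within $O(\delta)$ of a unimodular multiple
of $e^{2\pi iA^\circ}$, which is scalar on
$\bbC e_0\oplus E\oplus\bbC e_\infty$. As $\gamma$ is short, $\Pi_1$ is also
within $O(\delta)$ of the operator that fixes $e_0$ and $e_\infty$ and acts
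on~$T_yM$ by Levi-Civita holonomy. Hence the Levi-Civita holonomy is within
$O(\delta)$ of the identity on~$E$.

Moving $y$ along $\eta\in T_yZ$ varies $\gamma$ by the Jacobi field that equals
$\eta$ at both ends. In a parallel frame, this field is therefore
$\eta+O(\delta|\eta|)$. So
$dx(\eta)=\Omega(\eta,\xi)+O(\delta|\xi||\eta|)$, and taking $\eta$ close
to~$-J\xi$ proves~\eqref{eq:grad}.

\emph{The maximum.}
Choose $\Theta_j\to\infty$ so slowly that
$\Theta_j|d\mathbf I|\le\frac14|\xi|$. Let $y_j$ maximize
\[
x-\Theta_j\,\bigl|\mathbf I-\mathbf I(y_j^\circ)\bigr|
\]
on the compact set~$Z$. Pass to a limit~$\sigma\in\Lambda$ of the states
at~$y_j$, and to limits of $x$ and~$\xi$. Comparison with $y_j^\circ$ shows
that $x=\pi+t$ with $0\le t\le C\delta$. By~\eqref{eq:cons}, it also shows that
$A=A(\sigma)$ has the same characteristic polynomial as~$A^\circ$.

By Lemma~\ref{lem:orbit}, $A=b$ on~$\cE$ and $A=a-\la\nu,\cdot\,\ra\nu$
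on~$\cF$. Here $|\nu|^2=O(\delta)$, since $\sigma$ is within $\delta$
of~$\sigma^\circ$. As $y_j\in Z$, one has $e_0=v_\cE+v_\cF$, with
\[
m:=\la v_\cE,v_\cE\ra=-\la v_\cF,v_\cF\ra=1+O(\delta).
\]
Therefore
\begin{equation}\label{eq:Ke0}
e^{2ix(A-a)}e_0=e^{-2it}v_\cE+v_\cF-2ix\la\nu,v_\cF\ra\nu .
\end{equation}
On the other hand, $\nabla e_0=\omega$ gives
$\Pi_1^{-1}e_0=e_0+\xi+O(|\xi|^2)$. By~\eqref{eq:hol}, this vector is a
unimodular multiple of~\eqref{eq:Ke0}.

Comparing $\bbC^n$-components gives $|\xi|\le C(t+|\nu|^2)$. Pairing
with~$e_0$ and taking the imaginary part in~\eqref{eq:Ke0} then gives
\[
m\sin2t+2x\,|\la\nu,v_\cF\ra|^2\le C|\xi|^2\le C\,(t+|\nu|^2)^2 .
\]
Now $t\ge0$, and $|\la\nu,v_\cF\ra|\ge|\nu|/C$ because $\nu$ is null and
$v_\cF$ is uniformly timelike. For small~$\delta$, it follows that $t=0$ and
$\nu=0$.

The span of $e_0$ and $Ae_0$ is now $A$-invariant, with eigenvalues $a$
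and~$b$. Thus $T=0$ and $\sigma\in\Un(n)\cdot\sigma^\circ$. In particular,
$y_j$ is an interior point of~$U$ for large~$j$. Maximality and
\eqref{eq:grad} now give
$\frac12|\xi|\le\Theta_j|d\mathbf I|\le\frac14|\xi|$ at~$y_j$. Hence
$\xi(y_j)=0$.

\emph{Propagation.}
The zero set of $\xi$ is open and closed in~$U$, because $M_j$ has positive
injectivity radius. Let $U_0$ be its component through~$y_j$. On~$U_0$, the
holonomy $K$ is scalar and $x$ is a constant that tends to~$\pi$.
By~\eqref{eq:hol}, any limit of states at points of~$U_0$ has $e^{2\pi iA}$
scalar. Such an $A$ is diagonalizable, and its eigenvalues differ by integers.

At~$y_j$, this shows that $\sigma^\circ$ is symmetric. For any other such
limit, $A$ is trace-free and close to~$A^\circ$, so $(A-a)(A-b)=0$ with the
same multiplicities. As before, the limit then lies in
$\Un(n)\cdot\sigma^\circ$. So $U_0$ lies in the interior of~$U$ for large~$j$.
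It is thus open and closed in~$M_j$, and $U_0=M_j$.
\end{proof}

The proof also shows that $\xi\equiv0$. This will be used
in~\S\ref{ssec:fib}.

\subsection{Excluding cusps}

\begin{proposition}\label{prop:cusp}
If every vertex in $\Lambda$ has $H=aI$, then every state in~$\Lambda$ is such
a vertex.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:orbit}, for each state in $\Lambda$ the characteristic
polynomial of~$A$ is $(t-a)^{n+1}(t-b)$, with $b=-(n+1)a$. Moreover $A$ is
annihilated by $Q=(t-a)^2(t-b)$. So the span of $e_0$, $e_\infty$, and $T$ is
$A$-invariant. If $T\ne0$, this span is cyclic of dimension three, with
characteristic polynomial~$Q$. Whether or not $T=0$, it follows that, for some
unit vector~$w$,
\[
H=aI+(\lambda-a)\,ww^*,\qquad T=\tau w,\qquad
(t-\lambda)(t^2+ht+V)+\tau^2=Q(t).
\]
Here $\lambda\ge b$ because $Q(\lambda)=\tau^2$, and $\lambda\le a$ by
Lemma~\ref{lem:orbit}(1).

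For large~$j$, the lowest eigenvalue $b$ of~$A$ on~$M_j$ is therefore real and
simple, and its eigenline bundle~$\cE$ is positive definite. Define smooth
functions on~$M_j$ by
\[
\rho=-\tfrac{n+2}{n+1}\,b,\qquad u=\rho\,\la\pi_\cE e_0,\pi_\cE e_0\ra .
\]
The function $u$ is scale invariant, and $\rho=a-b$ on~$\Lambda$.

Consider a state in~$\Lambda$ with $\rho=1$. Then
$u=\la(A-a)e_0,(A-a)e_0\ra=h+2a=\lambda-b$. Hence $0\le u\le1$, with $u=1$
exactly at the vertex. Also $\tau^2=u(1-u)^2$. By~\eqref{eq:str}, the gradient
of $u$ is~$2T$, and its Hessian is $2(H^2+hH+V)$. The eigenvalues of this
Hessian are
\begin{equation}\label{eq:hess}
2(1-u)(1-3u)\qquad\text{and}\qquad-2u(1-u).
\end{equation}

Suppose that $\Lambda$ contains a state with $u<1$. Since $b$ is a simple root
of~$Q$, equation~\eqref{eq:ode} shows that $\Lambda$ then contains a state
with $u=0$. At such a state, $\cE=\bbC w$ and
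$\nabla(\pi_\cE e_0)=\pi_\cE\omega$. So $D=\{u=0\}\subset M_j$ is a nonempty
compact submanifold of real codimension two, with normal bundle~$\cE$. Its
tangent spaces are within $o(1)$ of~$w^\perp$.

The function $u$ has a Morse-Bott minimum along~$D$ and no other critical
point in $\{u\le1-\delta\}$. That set is therefore a disc bundle over~$D$, and
$M'=\{u\ge1-\delta\}$ is a deformation retract of $M_j\setminus D$. For
small~$\delta$, the sectional curvature of $M'$ is negative, since $H$ is close
to~$aI$ there. By~\eqref{eq:hess}, its boundary is strictly convex. Thus the
universal cover of~$M'$ is a $\operatorname{CAT}(-k)$ space for some $k>0$.
So $\pi_1(M')$ is torsion-free and hyperbolic, and the centralizer of each
nontrivial element is infinite cyclic~\cite[III.$\Gamma$.3]{BH}.

The meridian of $D$ is nontrivial in~$\pi_1(M')$. To see this, rescale so that
$\rho=1$ at a point of~$D$. Take the geodesic disc in the direction~$w$ at that
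point, out to the radius at which the exact solution reaches
$u=1-\frac12\delta$. Its boundary lies in~$M'$ and is homotopic
in~$M_j\setminus D$ to a meridian. By~\eqref{eq:disc}, the disc has area
$\pi(1-\frac12\delta)+o(1)$ and boundary length~$O(\delta)$.

If this boundary were null-homotopic in~$M'$, a geodesic cone in the universal
cover would fill it by a disc of diameter~$O(\delta)$ and area~$O(\delta^2)$.
By~\eqref{eq:tractor}, the Chern form of
$\cE^{n+2}\otimes(\det\cT)^{-1}$ is $(n+1)\,\Omega/\pi+o(1)$ on both discs. The
degree of this line bundle on the resulting sphere would be
\[
(n+1)\bigl(1-\tfrac12\delta\bigr)+O(\delta^2)+o(1),
\]
which is not an integer.

Now let $\Sigma$ be a component of $\partial M'$. It is an oriented circle
bundle over a component $D_0$ of~$D$, so the class of the fiber is central
in~$\pi_1(\Sigma)$. The image of $\pi_1(\Sigma)$ in $\pi_1(M')$ is therefore
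infinite cyclic. This gives a class in $H^1(\Sigma,\bbR)$ that is nonzero on
the fiber. By the Gysin sequence, $c_1(\cE)=0$ in $H^2(D_0,\bbR)$.

However, by~\eqref{eq:tractor}, the curvature of~$\cE$ along~$D$ is
$2i(b+a+h)\,\Omega=-2i\rho\,\Omega$, up to a relative error~$o(1)$. So the
$(n{-}1)$-st power of the Chern form of~$\cE$ is a volume form on~$D_0$. Since
$n\ge2$, this is a contradiction.
\end{proof}

\subsection{The fibration}\label{ssec:fib}

\begin{proposition}\label{prop:fib}
In the situation of Proposition~\ref{prop:sphere}, let $\sigma^\circ$
correspond to $X=M^p_4\times M^q_{-4}$, so that $p\ge1$ and $q=n-p$. For
large~$j$, the manifold $M_j$ is a holomorphic $\CP^p$-bundle over a compact
K\"ahler manifold whose curvature is within $o(1)$ of that of~$M^q_{-4}$.
\end{proposition}

\begin{proof}
The curvature of $M_j$ converges uniformly to that of~$X$, and all its
covariant derivatives tend to zero. Let $E^+\subset TM_j$ be the sum of the
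eigenspaces of~$H$ with eigenvalues near~$b$. Call a holomorphic immersion
$f:\CP^1\to M_j$ a \emph{line} if its second fundamental form, and its angle
with~$E^+$, are at most~$\delta$.

\emph{Lines exist.}
Take $y$, $w$, $y'$ as in the proof of Proposition~\ref{prop:sphere}. Take a
projective line $\ell\subset X$ and antipodal points $o,o'\in\ell$. Identify
$T_oX$ with $T_yM$ unitarily, so that the positive factor corresponds to~$E^+$
and a geodesic of~$\ell$ from $o$ to~$o'$ has initial velocity~$w$. Identify
$T_{o'}X$ with $T_{y'}M$ by parallel transport.

Consider the map $\exp_y\circ\exp_o^{-1}$ on a small ball about~$o$, and the
map $\exp_{y'}\circ\exp_{o'}^{-1}$ on a thin neighborhood of the complement
in~$\ell$ of a smaller ball. By the Jacobi equation, both pull back the
K\"ahler structure of~$M_j$ to structures that converge smoothly to that
of~$X$. The overlap of their domains may be taken to retract onto a circle
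in~$\ell$. Because $\xi(y)=0$, the second map lifts through the first on this
overlap. The lift is almost an isometry and is close to the identity to first
order along the geodesic, so it converges smoothly to the identity.

Interpolating, one gets immersions into~$M_j$ of a fixed neighborhood
of~$\ell$, along which the K\"ahler structures converge smoothly to that
of~$X$. Since $H^1(\ell,TX)=0$, the implicit function theorem for holomorphic
spheres~\cite[Chapter~3]{MS} deforms $\ell$ to a line in~$M_j$.

\emph{The space of lines.}
The induced metric on a line has curvature $4+O(\delta)$. By elliptic
estimates, the lines in each~$M_j$ thus form a compact set modulo
reparametrization. For the same reason, given a line in each~$M_j$, the tubes
around them defined by the normal exponential maps subconverge smoothly. The
limit tube is simply-connected and locally isometric to~$X$, so it develops
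into~$X$. Its central sphere has area $\pi+O(\delta)$, and so becomes a
projective line.

It follows that, for large~$j$, every line satisfies its defining inequalities
with $o(1)$ in place of~$\delta$. So small deformations of lines are lines.
The normal bundle $\cO(1)^{p-1}\oplus\cO^q$ of~$\ell$ is rigid, and hence
\[
f^*TM_j\cong\cO(2)\oplus\cO(1)^{p-1}\oplus\cO^q
\]
for every line~$f$. The ample summand, which is generated by the sections that
vanish at a given point, is within $o(1)$ of~$E^+$. Since $f^*TM_j$ is globally
generated, the pointed lines form a compact complex manifold, and the
evaluation map to~$M_j$ is a submersion. In particular, this map is onto.

\emph{The foliation.}
On a fiber of the evaluation map, the ample summand defines a holomorphic map
into a small ball in a Grassmannian. This map is locally constant. One thus
gets a holomorphic subbundle~$T^+$ of the tangent bundle of a finite covering
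space of~$M_j$, whose points are the components of the fibers.

In local holomorphic coordinates, $T^+$ converges uniformly, and hence
smoothly, to the positive factor of~$TX$. So the quotient by~$T^+$ has
curvature $o(1)$ along any lifted line, and is therefore trivial on it.
Consequently, $T^+$ is the ample summand along every lifted line. This shows
that $T^+$ descends to~$M_j$. The Frobenius tensor
$\Lambda^2T^+\to TM_j/T^+$ vanishes on each line, since it maps a sum of
positive line bundles to a trivial bundle. So $T^+$ is integrable.

The leaves are complete and have second fundamental form~$o(1)$, so their
curvature is close to that of~$M^p_4$. They are compact by Myers' theorem, and
biholomorphic to~$\CP^p$ by the Siu-Yau theorem on positive bisectional
curvature~\cite{SY}. By Reeb stability, they are the fibers of a holomorphic
submersion $\varpi:M_j\to N$. It is locally trivial, since its compact fibers
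are all biholomorphic~\cite{FG}.

Finally, the tubes around the fibers, together with their foliations, converge
smoothly to a tube around a fiber of $X\to M^q_{-4}$. So the closed
$(1,1)$-form
\[
\Omega_N=\frac{\varpi_*\Omega^{p+1}}{(p+1)\,\varpi_*\Omega^p},
\]
whose denominator is a constant, is locally smoothly close to the K\"ahler form
of~$M^q_{-4}$.
\end{proof}

\subsection{The pinching theorem}\label{ssec:main}

\begin{theorem}\label{thm:main}
For every $n\ge2$ and $\delta>0$, there is an $\eps>0$ with the following
property. Let $(M,g)$ be a compact K\"ahler $n$-manifold with $|B|\le\eps|R|$
at every point, and suppose that $g$ is not flat. Then there exist an integer
$p$ with $0\le p\le n$, a positive function~$c$ on~$M$ that is constant if
$p>0$, and a K\"ahler metric~$g'$ in the class of~$g$ with
$|g'-g|_g\le\delta$, such that the following hold.
\begin{enumerate}
\item At each point, in a suitable unitary frame, the curvature~$R'$ of~$g'$ is
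within $\delta c$ of the curvature of $M^p_c\times M^{n-p}_{-c}$, and
$|\nabla R'|\le\delta c^{3/2}$.
\item $M$ is a holomorphic $\CP^p$-bundle over a compact K\"ahler manifold~$N$
whose curvature at each point is within $\delta c$ of that of~$M^{n-p}_{-c}$.
\end{enumerate}
Here $N=M$ if $p=0$, and $N$ is a point if $p=n$.
\end{theorem}

\begin{proof}
Otherwise, for some~$\delta$, there is a sequence of counterexamples with
$\eps_j\to0$. Proposition~\ref{prop:smooth} replaces it by an asymptotically
Bochner-K\"ahler sequence $(M_j,g_j')$. If $\Lambda$ contains a vertex with
$H\ne aI$, then Propositions \ref{prop:sphere} and~\ref{prop:fib} give the
conclusion, with $p\ge1$, for infinitely many~$j$. If not, then
Proposition~\ref{prop:cusp} gives it with $p=0$ and $c=4\rho$. In both cases,
the bound on~$\nabla R'$ follows from \eqref{eq:curv} and~\eqref{eq:str},
because $T=0$ on~$\Lambda$.
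\end{proof}

\begin{corollary}
There is an $\eps(n)>0$ such that a compact $\eps(n)$-pinched K\"ahler
$n$-manifold is flat, or is biholomorphic to~$\CP^n$, or has non-elementary
hyperbolic fundamental group. In particular, if its Ricci curvature is
positive, it is biholomorphic to~$\CP^n$.
\end{corollary}

\begin{proof}
For small~$\delta$, the base $N$ has negative sectional curvature, and
$\pi_1(M)=\pi_1(N)$. The last statement follows from Myers' theorem.
\end{proof}

\begin{remark}[The case $B=0$]
If $g$ is Bochner-K\"ahler and not flat, then $\kappa>0$ everywhere, since
$\{0\}$ is an orbit. The constant sequence $(M,g)$ is then asymptotically
Bochner-K\"ahler. Propositions \ref{prop:sphere} and~\ref{prop:cusp} show that
all its states are symmetric vertices, which is the theorem of Kamishima and
Bryant. Bryant's examples show that Theorem~\ref{thm:main} fails both for
compact orbifolds and for complete manifolds.
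\end{remark}

\section{Final remarks}\label{sec:final}

\subsection{The diffeomorphism type}

\begin{theorem}\label{thm:diffeo}
For every $n\ge2$ and every~$\chi_0$, there is an $\eps>0$ such that each
compact $\eps$-pinched K\"ahler $n$-manifold with $|\chi(M)|\le\chi_0$ is
diffeomorphic to a Bochner-K\"ahler manifold.
\end{theorem}

\begin{proof}
Take a sequence of counterexamples with $\eps_j\to0$. Apply
Theorem~\ref{thm:main} with $\delta_j\to0$. One may assume that $p$ and
$q=n-p$ are fixed. The case $q=0$ is clear.

If $q=1$, then $N$ is a hyperbolic Riemann surface. Every
$\operatorname{PU}(p{+}1)$-bundle over~$N$ has a flat connection, because each
central element of $\operatorname{SU}(p{+}1)$ is a commutator. So $M$ is
diffeomorphic to a quotient of $M^p_c\times M^1_{-c}$.

Let $q\ge2$. Since $\chi(M)=(p+1)\chi(N)$, the Chern-Gauss-Bonnet formula
bounds $\int_Nc^q\,dv$ above and below by positive constants. If $p=0$, the
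Chern-Weil formulae then show that the integer
$\bigl(2(n+1)c_2-nc_1^2\bigr)c_1^{n-2}$ tends to zero, and so is eventually
zero. As the canonical bundle is ample, $M$ is then a ball quotient by Yau's
theorem~\cite{Ya}.

If $p>0$, scale so that $c=4$. Then $N$ has bounded volume, pinched negative
curvature, and real dimension at least four. By Gromov's theorem~\cite{Gr2},
such manifolds have bounded diameter. So the manifolds $(M_j,g'_j)$ have
bounded curvature and diameter, and their volumes are bounded below. A
subsequence converges in the Cheeger-Gromov sense to a compact manifold locally
isometric to $M^p_4\times M^q_{-4}$. Its terms are eventually diffeomorphic to
this limit, which is a contradiction.
\end{proof}

\subsection{Almost flat projective bundles}
The bound on $\chi(M)$ cannot be dropped. The construction below uses the
familiar device of making a bundle almost flat by passing to abelian covers.

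\begin{theorem}\label{thm:example}
For every $n\ge3$ and $\eps>0$, there is a compact $\eps$-pinched K\"ahler
$n$-manifold that is not homotopy equivalent to any compact Bochner-K\"ahler
manifold.
\end{theorem}

\begin{proof}
By Kazhdan~\cite{Kz}, some compact arithmetic quotient of~$M^2_{-4}$ carries a
nonzero holomorphic $1$-form~$\alpha$. The commensurator of the lattice is
dense in $\operatorname{PU}(2,1)$, so it contains an element~$\psi$ with
$\alpha\w\psi^*\alpha\ne0$. Both forms descend to a finite cover~$N$, whose
Albanese map $\mathsf a:N\to\operatorname{Alb}N$ therefore has two-dimensional
image. Choose an ample Hermitian line bundle on $\operatorname{Alb}N$ whose
Chern form~$\theta$ is translation invariant.

Let $N_m$ be a component of $\{(y,z):\mathsf a(y)=mz\}$. It is a finite
covering space of~$N$. Pull the ample bundle back to~$N_m$ by
$(y,z)\mapsto z$, and call the result~$L_m$. The Chern form of $L_m$ is
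$m^{-2}\mathsf a^*\theta$, so $c_1(L_m)^2>0$.

Put $p=n-2$ and $M_m=\mathbb P(L_m\oplus\cO^p)$. On $M_m$, take the pullback of
the K\"ahler form of~$N$ plus $\pi$ times the Chern form of~$\cO(1)$. Over the
lifts of finitely many fixed balls covering~$N$, these forms converge smoothly
and uniformly to the K\"ahler form of $M^p_4\times M^2_{-4}$. So $M_m$ is
$\eps$-pinched for large~$m$.

The universal cover of $M_m$ is homotopy equivalent to~$\CP^p$. So a compact
Bochner-K\"ahler manifold homotopy equivalent to~$M_m$ would be a quotient of
$M^p_c\times M^2_{-c}$ with $c>0$. The K\"ahler form of the first factor would
give a real cohomology class that is nonzero on~$\pi_2$ and whose
$(p{+}1)$-st power vanishes.

On~$M_m$, such a class is a multiple of $\zeta+e$, where $\zeta=c_1(\cO(1))$
and $e\in H^2(N_m,\bbR)$. Here $\zeta^{p+1}=\zeta^pl$ with $l=\pm c_1(L_m)$, so
\[
0=(\zeta+e)^{p+1}=\zeta^p\bigl(l+(p+1)e\bigr)+\tbinom{p+1}2\,\zeta^{p-1}e^2 .
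\]
By the Leray-Hirsch theorem, $l=-(p+1)e$ and $e^2=0$. This contradicts
$l^2>0$.
\end{proof}

\subsection{Limitations}
The proof of Theorem~\ref{thm:main} is by contradiction and gives no explicit
value of~$\eps$. Without a bound on the Euler characteristic, no claim is made
that the base~$N$ is a ball quotient. The construction in
Theorem~\ref{thm:example} does not apply when $n=2$.

\appendix

\section{Proof of the Regularization Result}\label{app}

This appendix proves Proposition~\ref{prop:smooth}. Let $\bbB_t$ be the ball of
radius~$t$ in~$\bbC^n$, and let $G_0$ be the flat metric. Fix $s=4n$ and a
small $\eta=\eta(n)>0$.

A \emph{chart of size $r$ at $y$} is a holomorphic map $f:\bbB_1\to M$, not
necessarily injective, such that $f(0)=y$ and $G=r^{-2}f^*g$ satisfies
$|G-G_0|\le\eta$. Let $r(y)>0$ be the supremum of the sizes of charts at~$y$.
A path from $f(z)$ of length less than $\frac12r(1-|z|)$ lifts uniquely to a
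path from~$z$. Restricting charts to smaller balls, one sees that the function
$r$ is either identically infinite or finite and $2$-Lipschitz.

\subsection{Estimates in a chart}
For a real $(1,1)$-form~$\chi$, let $B_0\chi$ be the harmonic part of the
quartic polynomial
$\sum\partial_k\partial_{\bar l}\chi_{\alpha\bar\beta}\,
z_\alpha z_k\bar z_\beta\bar z_l$. The system $(d\chi,B_0\chi)$ has injective
symbol. Indeed, at the covector $\Re dz_1$, the symbol of~$d$ annihilates only
the multiples of $i\,dz_1\w d\bar z_1$. The harmonic part of $|z_1|^4$ is
nonzero because $n\ge2$.

Write $G'$ and $G''$ for the first and second coordinate derivatives of~$G$.
The curvature of~$G$ is
$-\partial_k\partial_{\bar l}G_{\alpha\bar\beta}+O(|G'|^2)$, so pinching gives
\[
|B_0G|\le C(\eta+\eps)\,|G''|+C\,|G'|^2 .
\]
For $\frac12\le t<1$, the Gagliardo-Nirenberg inequality gives
$\||G'|^2\|_{L^s(\bbB_t)}\le C\eta\,(\|G''\|_{L^s(\bbB_t)}+1)$. The K\"ahler
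form of $G$ is closed. So, for small $\eta$ and~$\eps$, the interior
Calder\'on-Zygmund estimate yields
\[
\|G''\|_{L^s(\bbB_t)}\le\tfrac12\|G''\|_{L^s(\bbB_{t'})}+C\,(t'-t)^{-2},
\qquad\tfrac12\le t<t'<1 .
\]
The standard iteration gives $\|G''\|_{L^s(\bbB_{7/8})}\le C$. If $r$ were
infinite, this would give $\int|R|^s\le Cr^{2n-2s}$ over any unit ball for all
large~$r$, and $g$ would be flat. So $r$ is finite.

As $j\to\infty$, the metrics $G$ of any sequence of charts subconverge, weakly
in $W^{2,s}$ and strongly in~$C^1$, to a K\"ahler metric~$\bar G$. The Bochner
tensor is affine in the second derivatives, so it vanishes for~$\bar G$.
Applying the same linear estimate to difference quotients, repeatedly, shows
that $\bar G$ is smooth on~$\bbB_{3/4}$, with bounds in each $C^k$ that depend
only on $n$ and~$k$.

The local $\partial\bar\partial$-lemma and Schauder estimates now give the
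following. For each chart $f$ of~$M_j$, there is a function $\psi_f$
on~$\bbB_{1/2}$ with $\|\psi_f\|_{C^2}=o(1)$ such that
$r^{-2}f^*\Omega+\ddb\psi_f$ is Bochner-K\"ahler and is uniformly bounded in
each~$C^k$.

\subsection{Patching}
Put $\vartheta=10^{-3}$. Choose a maximal family of points~$y_\alpha$ for which
the balls of radius $\vartheta r(y_\alpha)/10$ about them are disjoint. Choose
charts $f_\alpha$ at~$y_\alpha$ of sizes $r_\alpha\ge\frac12r(y_\alpha)$. Every
point is within $\frac12\vartheta r_\alpha$ of some~$y_\alpha$. By a packing
argument in a single chart, every point lies in a bounded number of the sets
$f_\alpha(\bbB_{4\vartheta})$.

Let $m_\alpha$ be the number of $f_\alpha$-preimages of~$y_\alpha$
in~$\bbB_\vartheta$. Then:
\begin{enumerate}
\item a point within $\frac12\vartheta r_\alpha$ of~$y_\alpha$ has at least
$m_\alpha$ preimages in~$\bbB_{2\vartheta}$;
\item every point has at most $Cm_\alpha$ preimages in~$\bbB_{4\vartheta}$.
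\end{enumerate}
Statement (1) follows by lifting a short path from each preimage
of~$y_\alpha$. Path lifting also reduces (2) to counting the preimages
of~$y_\alpha$ in~$\bbB_{9\vartheta}$. Cover this ball by a bounded number of
sets of diameter~$\vartheta/2$, and let $z_1,\dots,z_m$ be the preimages in one
of them. Path lifting defines an injective map $\varphi$ on the ball of
radius~$\vartheta$ about~$z_1$, with $\varphi(z_1)=0$ and
$f_\alpha\circ\varphi=f_\alpha$. It carries $z_1,\dots,z_m$
into~$\bbB_\vartheta$. So $m\le m_\alpha$, which proves~(2).

Fix a smooth $\chi\ge0$ that equals $1$ on~$\bbB_{2\vartheta}$ and is supported
in~$\bbB_{3\vartheta}$. Define
\[
\psi(y)=
\frac{\sum_\alpha m_\alpha^{-1}\sum_{f_\alpha(z)=y}\chi(z)\,r_\alpha^2\,\psi_{f_\alpha}(z)}
     {\sum_\alpha m_\alpha^{-1}\sum_{f_\alpha(z)=y}\chi(z)},
\qquad\Omega'=\Omega+\ddb\psi .
\]
By (1), the denominator is at least~$1$.

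Let $f$ be a chart at~$y$ of size at least $\frac12r(y)$, and rescale its size
to~$1$. On $\bbB_{\vartheta/10}$, each nonzero term above comes from a
holomorphic lift $\varphi:\bbB_{\vartheta/4}\to\bbB_{1/2}$ with
$f_\alpha\circ\varphi=f$ and $\varphi(0)\in\bbB_{4\vartheta}$. By Cauchy's
estimates and~(2), one can therefore write $f^*\psi=\sum_\nu w_\nu\psi_\nu$,
where
\[
\sum_\nu w_\nu=1,\qquad\sum_\nu\|w_\nu\|_{C^k}\le C_k,\qquad
\|\psi_\nu\|_{C^2}=o(1).
\]
Here each $\Omega_\nu=f^*\Omega+\ddb\psi_\nu$ is Bochner-K\"ahler, with uniform
$C^k$ bounds.

The differences $\psi_\nu-\psi_{\nu_0}$ are $o(1)$ in~$C^0$, and their complex
Hessians are bounded in each~$C^k$. By elliptic estimates and interpolation,
they are $o(1)$ in each~$C^k$ on a smaller ball. Hence
\[
f^*\Omega'-\Omega_{\nu_0}=\ddb\sum_\nu w_\nu(\psi_\nu-\psi_{\nu_0})
\]
is $o(1)$ in each~$C^k$. So $\Omega'$ defines a K\"ahler metric $g'$ with
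$|g'-g|=o(1)$ and
\[
|\nabla^kR'|\le C_k\,r^{-2-k},\qquad|\nabla^kB'|\le o(1)\,r^{-2-k}.
\]

\subsection{The scale}
It remains to find $c>0$ such that the function $\kappa$ of~$g'$ satisfies
$\kappa r^2>c^2$ for large~$j$. Fix a small~$c$, and suppose that the set
$\{\kappa r^2\le c^2\}$ is nonempty for infinitely many~$j$. Choose a
point~$y$ of this set at which $r$ is least, and rescale so that $r(y)=1$.

By homogeneity, there is a $c_1=c_1(n)>0$ such that exact solutions with
$|w|\le1$ and initial value $\kappa\le c^2$ satisfy $\kappa\le2c^2$ up to
time~$c_1/c$. Along a geodesic from~$y$ of length at most~$c_1/c$, the
structure equations hold up to~$o(1)$ as long as $r\ge\frac12$. So
$\kappa\le3c^2$ as long as $r\ge\frac12$. At a first point with $r=\frac12$,
one would have $\kappa r^2<c^2$, contrary to the choice of~$y$. Thus
$r>\frac12$ and $\kappa\le3c^2$ on the ball of radius~$c_1/c$ about~$y$.

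For a Bochner-K\"ahler metric, $\nabla^kR$ is a weighted homogeneous polynomial
in the state. So, for each~$k$ and all large~$j$, one has
$|\nabla^kR'|\le C_kc^{2+k}$ on this ball, with $C_k$ independent of~$c$.

Now apply the local construction of Tian and Yau~\cite[Proposition~1.2]{TY};
see also~\cite[Theorem~9]{WY}. From bounds on the curvature and finitely many
of its covariant derivatives on a unit ball, it produces a holomorphic
immersion of a Euclidean ball of definite radius, centered at the given point.
The pulled-back metric is uniformly equivalent to~$G_0$ and uniformly bounded
in~$C^1$. After scaling, a linear change of coordinates, and shrinking, this
gives a chart for~$g$ at~$y$ of size $c_2/c$, where $c_2=c_2(n)>0$. For
$c<c_2$, this contradicts $r(y)=1$, and Proposition~\ref{prop:smooth} is
proved.\qed

\end{document}
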